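\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cal}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\Msh}{\mathcal M^{\mathrm{Sh}}}
\newcommand{\Ralg}{\mathbb R_{\mathrm{alg}}}

\begin{document}
\title{Distal expansions of the complex field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an algebraically closed field cannot be made distal without producing the real field. If an $\aleph_1$-saturated distal structure interprets an algebraically closed field, then its Shelah expansion interprets the real field. Moreover, the algebraic numbers carry a unique Euclidean topology in which no definable set is dense and codense in a ball. It follows that distal expansions of the field of real algebraic numbers are noiseless, and that the complex field with the roots of unity has no distal expansion.
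\end{abstract}

\maketitle

\section{Introduction}

\emph{Distality} was isolated by Simon in \cite{Simon} to describe the dependent (NIP) theories that have no stable part. Distality is lost in reducts, but many of its combinatorial consequences are kept, so one would like to know which dependent structures have a distal expansion; see \cite{ACGZ}. The basic example is the complex field, which becomes distal once the real line is named.

We show that the real line is unavoidable here. In every distal expansion of an algebraically closed field, the definable sets respect a Euclidean topology on the algebraic numbers (Section \ref{porosity}), and the real field can be recovered from externally definable sets (Section \ref{realfield}). No order or topology is assumed to be given. In Section \ref{pairs} we apply this to pairs. G\"unayd\i n and Hieronymi \cite{GH} proved that dense pairs, tame pairs, and the real field with a cyclic or a suitable dense multiplicative subgroup are dependent. Hieronymi and Nell \cite{HN} showed that the dense examples are not distal, and distal expansions of dense pairs of fields were later found in \cite{CP,FK}. Our theorem shows that a pair has no distal expansion as soon as it defines a set that is dense and codense among the algebraic numbers of some interval.

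\medskip\noindent
We recall the definition.

\begin{defn}
A structure is \emph{distal} if the following holds in its elementary extensions. Let $(\vec a_i)_{i\in\Q}$ be an indiscernible sequence, and suppose that $(\vec a_i)_{i\neq 0}$ is indiscernible over $\vec b$. Then $(\vec a_i)_{i\in\Q}$ is indiscernible over $\vec b$.
\end{defn}

\noindent
Distal structures are dependent. Apart from this we use only the definable strong Erd\H os--Hajnal property of Chernikov and Starchenko. A pair of sets $X_1,X_2$ is \emph{homogeneous} for a relation $E$ if $X_1\times X_2$ is contained in $E$ or disjoint from $E$.

\begin{fact}[{\cite[Theorem 3.1]{CS}}]\label{EH}
For every definable family of binary relations in a distal structure, there are $\delta>0$ and definable families $\Cal X_1,\Cal X_2$ with the following property. Given a relation $E$ in the family and finite sets $A_1,A_2$, there are $X_1\in\Cal X_1$ and $X_2\in\Cal X_2$ such that $X_1,X_2$ is homogeneous for $E$ and $|X_j\cap A_j|\geq\delta|A_j|$ for $j=1,2$.
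\end{fact}

\noindent
The version for families follows by absorbing the parameter into the second variable. The version for imaginary sorts follows by choosing representatives.

\medskip\noindent
Let $\Cal M$ be distal, and let $K$ be a field interpretable in $\Cal M$ that contains an algebraic closure $F$ of $\Q$. This covers all interpretable algebraically closed fields, since these have characteristic zero by \cite[Corollary 6.3]{CS}.

\begin{defn}
Let $\sigma:F\to\C$ be an embedding and $X\subseteq K^n$. A set $U\subseteq\C^n$ is \emph{$X$-homogeneous} (for $\sigma$) if $\{x\in F^n:\sigma x\in U\}$ is contained in $X$ or disjoint from $X$. A family $\Cal X$ of subsets of $K^n$ is \emph{$\sigma$-porous} if there is $\delta>0$ such that, for all $X\in\Cal X$ and $r>0$, every ball of radius $r$ contains an $X$-homogeneous ball of radius $\delta r$.
\end{defn}

\begin{thm}\label{main}
Let $\Cal M$, $K$ and $F$ be as above.
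\begin{enumerate}
\item There is an embedding $\sigma:F\to\C$ such that every definable family of subsets of $K^n$, for every $n$, is $\sigma$-porous. It is unique up to complex conjugation.
\item If $\Cal M$ is $\aleph_1$-saturated, then there are a subring $R$ of $K$ containing $F$ and a surjective homomorphism $\chi:R\to\C$ extending $\sigma$, such that $R$ and $\chi^{-1}(\R)$ are externally definable. In particular, the Shelah expansion of $\Cal M$ interprets the real field.
\end{enumerate}
\end{thm}

\noindent
Part (2) can be read as a distal counterpart of the theorem of \cite{OPP} that an algebraically closed field definable in an o-minimal field is definably isomorphic to the algebraic closure of that field. The closest earlier results on distal fields are the restriction on the characteristic in \cite{CS} and the characterization of distal henselian fields in \cite{ACGZ}. Earlier proofs that a structure has no distal expansion, such as those in \cite{CS,HNW,BL}, exhibit a relation without the strong Erd\H os--Hajnal property. Our argument also uses the definability of the homogeneous sets.

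\medskip\noindent
Several ideas are borrowed. Section \ref{limits} is in the spirit of arithmetic regularity for sets of bounded VC-dimension \cite{AFZ}. Section \ref{finite} adapts the incidence argument of \cite[Section 6]{CS}, which is credited there to a suggestion of Tao. The use of square roots to obtain the independence property from two independent places is familiar from \cite{Johnson}, and Lemma \ref{curve} is an elementary relative of the existence theorems in \cite{MB}. Standard part quotients in Shelah expansions were studied by Walsberg \cite{Walsberg}, and Proposition \ref{line} is a dependent analogue of a theorem of Marker \cite{Marker}.

\medskip\noindent
\emph{Notations, conventions.} Definability allows parameters and imaginary sorts. A set is \emph{externally definable} if it is the trace on $\Cal M$ of a set definable in an elementary extension. The \emph{Shelah expansion} $\Msh$ has a predicate for each such set. Number fields are subfields of $F$, and $O_L$ is the ring of integers of $L$. Balls and discs are open, $B$ is the unit ball of $\C^n$, and $\lambda$ is Lebesgue measure. A measurable set is \emph{trivial} if it is null or conull. The objects $\Cal M$, $K$ and $F$ are fixed until Section \ref{pairs}.

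\section{Limits of definable sets}\label{limits}

This section contains the analytic preparation. We restrict definable sets to finer and finer lattices in a number field, and show that they converge to measurable sets. The main theorem is then reduced to finding the places on which such a limit can depend.

\medskip\noindent
Let $\Cal X$ be a definable family of subsets of $K^n$. Its \emph{line family} $\Cal L$ consists of the sets
$$\{t\in K: a+tb\in X\},\qquad X\in\Cal X,\quad a,b\in K^n.$$
It is a definable family, so it has finite VC-dimension. It is invariant under multiplication by elements of $K^\times$. We write $\Cal L|T$ for $\{S\cap T:S\in\Cal L\}$. The next fact is the packing theorem for VC-classes \cite{Haussler}, applied to the dual class.

\begin{fact}\label{packing}
For all $d$ and $\eps>0$ there is $m$ with the following property. Let $T$ be a finite set with $|T|\geq m$, and let $S$ be a random subset of $T$ whose values lie in a family of VC-dimension at most $d$. Then there are distinct $t,t'\in T$ such that $S$ contains exactly one of $t,t'$ with probability less than $\eps$.
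\end{fact}

\noindent
Let $L$ be a totally complex number field. For a finite place $v$, let $G_v$ be the completion of $O_L$ at $v$. For an infinite place $v$, let $G_v:=\C$, with $L$ acting through an embedding that induces $v$. Put
$$G:=\prod_v G_v^n=G_\infty\times G_{\rm fin},\qquad \Lambda:=O_L^n,\qquad \iota_k(a):=(a/k!,\,a)\in G\quad(a\in\Lambda).$$
Let $\|x\|$ be the largest Euclidean norm of a component of $x$ at an infinite place. Put $\Omega_r:=\{x\in G:\|x\|<r\}$ and $\Lambda_k(r):=\iota_k^{-1}(\Omega_r)$.

A \emph{cell} is the product of a bounded box in $G_\infty$ and a coset of $qG_{\rm fin}$, where $q$ is a positive integer. A set is \emph{elementary} if it is a finite union of cells. Let $\mu_k$ be the counting measure on $\Lambda$ divided by $(k!)^{n[L:\Q]}$. By counting lattice points, there is a Haar measure $\mu$ on $G$ such that $\mu_k(\iota_k^{-1}E)\to\mu(E)$ for every elementary $E$.

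\medskip\noindent
Let $D_k\subseteq\Lambda$, where $k$ ranges over an infinite set of positive integers, and let $Z\subseteq G$ be Borel. We write $D_k\to Z$ if for all $r,\eps>0$ there is an elementary $E$ with
$$\mu\big((Z\triangle E)\cap\Omega_r\big)<\eps\quad\text{and}\quad\limsup_k\mu_k\big((D_k\triangle\iota_k^{-1}E)\cap\Lambda_k(r)\big)<\eps.$$
Approximation by elementary sets gives the following rules.
\begin{itemize}
\item Convergence commutes with boolean operations and with $x\mapsto -x$.
\item If $D_k\to Z$, then $\mu_k(D_k\cap\Lambda_k(r))\to\mu(Z\cap\Omega_r)$ for all $r$.
\item If $D_k\to Z$, $b_k\in\Lambda$ and $\iota_k(b_k)\to u$, then $D_k+b_k\to Z+u$.
\end{itemize}
Every $u\in G$ is the limit of some sequence $\iota_k(b_k)$.

\begin{prop}\label{limit}
Let $\Cal X$ be a definable family with line family $\Cal L$, let $X_k\in\Cal X$, and put $D_k:=\{a\in\Lambda:a/k!\in X_k\}$. Then a subsequence of $(D_k)$ converges to some $Z\subseteq G$. For every $u\in G$ and every finite $T\subseteq O_L$,
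$$\{t\in T:w+tu\in Z\}\in\Cal L|T\quad\text{for almost all }w\in G.$$
\end{prop}

\begin{proof}
Fix $r$ and a small $\eps>0$. Implied constants depend only on $L$, $n$ and $r$, and $k$ is taken large. Let $m$ be given by Fact \ref{packing} for $\eps$ and the VC-dimension of $\Cal L$, and put $\rho:=\eps/m$.

Choose $a\in\Lambda_k(r)$ and $b\in\Lambda_k(\rho)$ uniformly and independently. The set of $t\in\{1,\dots,m\}$ with $a+tb\in D_k$ is the trace of a member of $\Cal L$. So there are $t<t'$ such that $1_{D_k}(a+tb)\neq1_{D_k}(a+t'b)$ with probability less than $\eps$. For fixed $b$, the laws of $a$ and $a+tb$ differ by $O(\eps)$ in total variation. Hence, with $s:=t'-t$, we have $1_{D_k}(a)\neq1_{D_k}(a+sb)$ with probability $O(\eps)$. For $a\in\Lambda$ let $h_k(a)$ be the probability, over $b$, that $a+sb\in D_k$. Then the mean of $|1_{D_k}-h_k|$ on $\Lambda_k(r)$ is $O(\eps)$.

Cover $\Omega_r$ by finitely many disjoint cells, each the product of a box of diameter less than $\eps\rho$ and a coset of $m!\,G_{\rm fin}$. If $\iota_k(a)$ and $\iota_k(a')$ lie in the same cell, then $(a-a')/s\in\Lambda_k(\eps\rho)$, and so $|h_k(a)-h_k(a')|=O(\eps)$. Round one value of $h_k$ on each cell to $0$ or $1$. This gives a union $E_k$ of these cells with
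$$\mu_k\big((D_k\triangle\iota_k^{-1}E_k)\cap\Lambda_k(r)\big)=O(\eps).$$
There are finitely many possibilities for $E_k$, so it is constant along a subsequence.

By a diagonal argument we get one subsequence and elementary sets $E^j$ with $\limsup_k\mu_k((D_k\triangle\iota_k^{-1}E^j)\cap\Lambda_k(j))\leq2^{-j}$ for all $j$. For $j<j'$ it follows that $\mu((E^j\triangle E^{j'})\cap\Omega_j)\leq2^{1-j}$. So the $E^j$ converge locally in measure to a set $Z$, and $D_k\to Z$.

For the last assertion, take $b_k$ with $\iota_k(b_k)\to u$. Let $S\subseteq T$ with $S\notin\Cal L|T$. The set of $a\in\Lambda$ with $\{t\in T:a+tb_k\in D_k\}=S$ is empty for all $k$. It converges to the set of $w$ with $\{t\in T:w+tu\in Z\}=S$, which is therefore null.
\end{proof}

\begin{defn}
Let $v$ be a place of $L$. A measurable set $Y\subseteq G_v^l$ is an \emph{$\Cal L$-set} if for almost all $(w,u)\in G_v^l\times G_v^l$ we have $\{t\in T:w+tu\in Y\}\in\Cal L|T$ for every finite $T\subseteq O_L$. The place $v$ is \emph{inactive} for $\Cal L$ if every $\Cal L$-set in $G_v$ is trivial.
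\end{defn}

\begin{cor}\label{reduction}
Let $Z$ be as in Proposition \ref{limit}. If all places of $L$ are inactive for $\Cal L$, then $Z$ is trivial. If all places except an infinite place $v_0$ are inactive, then $Z=\pi^{-1}(Y)$ up to a null set, where $\pi:G\to G_{v_0}^n=\C^n$ is the projection and $Y$ is an $\Cal L$-set.
\end{cor}

\begin{proof}
Let $v$ be inactive, and let $H\cong G_v$ be one of the $n$ coordinate subgroups of $G$ at $v$. Apply Proposition \ref{limit} to the elements $u\in H$. By Fubini's theorem, almost every slice of $Z$ parallel to $H$ is an $\Cal L$-set, and hence trivial. So $Z$ is invariant, up to null sets, under translation by $H$. The translations with this property form a closed subgroup of $G$. In the first case this subgroup is $G$, and in the second it contains $\ker\pi$. Applying Proposition \ref{limit} to $u\in G_{v_0}^n$ shows that $Y$ is an $\Cal L$-set.
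\end{proof}

\noindent
At an infinite place, the class of $\Cal L$-sets is invariant under the maps $w\mapsto\alpha w+\beta$ with $\alpha\in\C^\times$. It also satisfies a continuity estimate that does not depend on $L$.

\begin{lem}\label{continuity}
For all $\Cal L$, $n$ and $\eps>0$ there is $\eta>0$ such that every $\Cal L$-set $Y\subseteq\C^n$, at any infinite place of any $L$, satisfies
$$\lambda\{w\in B:1_Y(w)\neq1_Y(w+h)\}<\eps\quad\text{whenever }|h|\leq\eta.$$
\end{lem}

\begin{proof}
It suffices to obtain the bound $O(\eps)$, with a constant depending only on $n$. Let $\omega(h)$ be the probability that $1_Y(w)\neq1_Y(w+h)$, for $w$ uniform in $B$. Take $m$ and $\rho=\eps/m$ as in the proof of Proposition \ref{limit}, and apply Fact \ref{packing} with $w$ uniform in $B$ and $u$ uniform in $\rho B$. As in that proof, we get $s\in\{1,\dots,m\}$ such that the mean of $\omega$ on $s\rho B$ is $O(\eps)$. If $|h|\leq\eps\rho$, then the mean of $\omega$ on $h+s\rho B$ is also $O(\eps)$. Finally $\omega(h)\leq\omega(h+u)+\omega(u)+O(|h|)$ for all $u$. Averaging over $u\in s\rho B$ gives $\omega(h)=O(\eps)$.
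\end{proof}

\section{Finite places}\label{finite}

A finite place with a large residue field is inactive, because otherwise we could define an approximation to the incidence relation of a large finite plane.

\begin{prop}\label{finiteprop}
For every line family $\Cal L$ there is $q_0$ such that every finite place with at least $q_0$ residue classes, of any totally complex number field, is inactive for $\Cal L$.
\end{prop}

\begin{proof}
Put $f(x,y):=x_2-y_1x_1-y_2$ for $x,y\in K^2$. Let $\delta$ be given by Fact \ref{EH} for the relations $f(x,y)\in S$ with $S\in\Cal L$, and put $\eps:=\delta^2/6$. Let $v$ be a finite place of $L$ with $q$ residue classes, where $q$ is large. Let $\mathfrak p$ be the maximal ideal of $G_v$, and let $T\subseteq O_L$ be a set of representatives modulo $\mathfrak p$. Suppose that $Y\subseteq G_v$ is a nontrivial $\Cal L$-set.

Let $\beta$ be the density of $Y$ in a coset $\Delta$ of $\mathfrak p^j$. Choose $w\in\Delta$ and $u\in\mathfrak p^j$ uniformly and independently. For distinct $t,t'\in T$, the points $w+tu$ and $w+t'u$ are independent and uniform in $\Delta$. As $q$ is large, Fact \ref{packing} gives $2\beta(1-\beta)<\eps$. So $\beta<\eps$ or $\beta>1-\eps$.

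By the Lebesgue density theorem both cases occur. Hence there are a coset $\Delta$ of some $\mathfrak p^j$ and a coset $\Delta'\subseteq\Delta$ of $\mathfrak p^{j+1}$ that fall under different cases. Complementing $Y$ and the members of $\Cal L$ if necessary, assume that $Y$ has density less than $\eps$ in $\Delta$ and more than $1-\eps$ in $\Delta'$.

Now choose $w\in\Delta'$ and $u\in\mathfrak p^j$ uniformly and independently, and let $t\in O_L$. The point $w+tu$ is uniform in $\Delta'$ if $t\in\mathfrak p$, and uniform in $\Delta$ otherwise. So the equivalence
\begin{equation}\label{correct}
w+tu\in Y\iff t\in\mathfrak p
\end{equation}
fails with probability less than $\eps$. Call $(x,y)\in T^2\times T^2$ \emph{incident} if $f(x,y)\in\mathfrak p$, and \emph{correct} if \eqref{correct} holds for $t=f(x,y)$. There are $q^3$ incident pairs and fewer than $q^4$ other pairs. By Markov's inequality, with positive probability fewer than $\delta^2q^3/2$ incident pairs and fewer than $\delta^2q^4/2$ other pairs are incorrect. Since $Y$ is an $\Cal L$-set, we can fix such $w,u$ together with $S\in\Cal L$ such that
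$$f(x,y)\in S\iff w+f(x,y)u\in Y\qquad(x,y\in T^2).$$
Fact \ref{EH} gives $A_1,A_2\subseteq T^2$, each of size at least $\delta q^2$, that are homogeneous for the relation $f(x,y)\in S$.

We count the number $I$ of incident pairs in $A_1\times A_2$, as in \cite{Vinh}. For uniform $y\in T^2$, the events that $(x,y)$ is incident have probability $1/q$, and any two of them are independent or disjoint. So the number of $x\in A_1$ incident with $y$ has mean $|A_1|/q$ and variance at most $|A_1|/q$. By the Cauchy--Schwarz inequality,
$$\big|I-|A_1||A_2|/q\big|\leq\sqrt{q|A_1||A_2|}\leq q^{5/2}.$$
For large $q$, the set $A_1\times A_2$ thus contains more than $\delta^2q^3/2$ incident pairs and more than $\delta^2q^4/2$ other pairs. So it contains a correct pair of each kind, contradicting homogeneity.
\end{proof}

\begin{remark}
If $\ell\geq q_0$ is an odd prime and $L$ contains a primitive $\ell$-th root of unity, then $L$ is totally complex and all its residue fields have at least $\ell$ elements. So all finite places of $L$ are inactive for $\Cal L$.
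\end{remark}

\section{Infinite places}\label{infinite}

In this section we find the embedding $\sigma$. We then construct number fields in which the place of $\sigma$ is the only one that can be active.

\begin{lem}\label{seeing}
For every line family $\Cal L$ and every $m\geq 1$ there is $\eta=\eta(\Cal L,m)\in(0,\frac12)$ with the following property. Suppose that $\tau:L\to\C$ induces a place that is not inactive for $\Cal L$. Let $T_0,T_1\subseteq L$ have at most $m$ elements each, with $|\tau t|<\eta$ for $t\in T_0$ and $|\tau t-1|<\eta$ for $t\in T_1$. Then some member of $\Cal L$ contains $T_1$ and is disjoint from $T_0$.
\end{lem}

\begin{proof}
Let $Y\subseteq\C$ be a nontrivial $\Cal L$-set at this place. As $\Cal L$ is invariant under dilations, the defining property of $Y$ holds for all finite $T\subseteq L$. The density of $Y$ in a disc varies continuously with the disc, and it takes values near $0$ and near $1$. After an affine change of variable we may therefore assume that $Y$ has density $\frac12$ in $B$.

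The pairs $(w,u)$ with $w\in B\setminus Y$ and $w+u\in B\cap Y$ form a set of measure $\pi^2/4$, on which $|u|<2$. Choose $\eta$ so that the estimate of Lemma \ref{continuity} holds with $\eps=1/(16m)$ for $|h|\leq2\eta$. For $t\in T_0$, the pairs in this set with $w+\tau(t)u\in Y$ have measure at most $4\pi\eps$. For $t\in T_1$, the same bound holds for the pairs with $w+\tau(t)u\notin Y$, by comparison with $w+u$. Since $8\pi m\eps<\pi^2/4$, the pairs with
$$\{t\in T_0\cup T_1:w+\tau(t)u\in Y\}=T_1$$
have positive measure. Hence $T_1\in\Cal L|(T_0\cup T_1)$.
\end{proof}

\noindent
Fix the numbers $\eta(\Cal L,m)$. We say that $\Cal L$ \emph{sees} an embedding $\tau$ of a number field if the conclusion of the lemma holds for all $m$, $T_0$ and $T_1$ as above. In that case $\Cal L$ also sees the restrictions of $\tau$ to subfields.

\begin{prop}\label{sigma}
There are a line family $\Cal L_0$ and an embedding $\sigma:F\to\C$ such that $\Cal L_0$ sees the restriction of $\sigma$ to every number field.
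\end{prop}

\begin{proof}
Apply Fact \ref{EH} to equality on $K$, and let $\Cal L_0$ be the line family of $\Cal X_1$. Let $L$ be a totally complex number field whose finite places are inactive for $\Cal L_0$. Take $A_1=A_2=\Lambda_k(1)/k!$. For large $k$ we get disjoint sets $X_k\in\Cal X_1$ and $X_k'\in\Cal X_2$, each containing a proportion at least $\delta$ of $A_1$. The limit $Z$ obtained from the $X_k$ by Proposition \ref{limit} has density between $\delta$ and $1-\delta$ in $\Omega_1$. By Corollary \ref{reduction} and Lemma \ref{seeing}, $\Cal L_0$ sees some embedding of $L$.

Every number field is contained in such an $L$, by the remark in Section \ref{finite}. Since the space of embeddings $F\to\C$ is compact, $\sigma$ exists.
\end{proof}

\noindent
Fix $\Cal L_0$ and $\sigma$ from now on. We need algebraic points with prescribed conjugates.

\begin{lem}\label{curve}
Let $L_0$ be a totally complex number field, $c_1,\dots,c_m$ distinct positive integers, $e_1,\dots,e_m\in\{0,1\}$, and $\eta>0$. Then there are a number field $L\supseteq L_0$ and $z,y_1,\dots,y_m\in L$ such that for all $j$:
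\begin{enumerate}
\item $y_j^2-y_j=c_jz$;
\item $|\sigma y_j|<\eta$;
\item $|\tau y_j-e_j|<\eta$ for every $\tau:L\to\C$ other than $\sigma|L$ and its conjugate.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that some $e_j$ is $1$. The polynomials $1+4c_jz$ are independent modulo squares in $\C(z)$. So the equations in (1) define a geometrically irreducible curve over $\Q$. Let $C$ be its smooth projective model. The function $z$ is unramified over $0$, and there are distinct rational points $P,Q$ over $0$ with $y_j(P)=0$ and $y_j(Q)=e_j$ for all $j$. Choose disjoint coordinate discs $U_P,U_Q\subseteq C(\C)$ around them, on which each $y_j$ stays within $\eta$ of its value at the centre. Put $N:=C(\C)\setminus U_Q$, a compact set.

Let $A$ be the coordinate ring over $\Q$ of the affine curve $C\setminus\{Q\}$. By the Weierstrass theorem for open Riemann surfaces \cite[\S26]{Forster}, some holomorphic function on $C(\C)\setminus\{Q\}$ has a simple zero at $P$ and no other zero. Holomorphic functions on a smooth affine curve are locally uniform limits of regular functions. So by Rouch\'e's theorem there is $g\in A\otimes\C$ such that $g$, and every holomorphic function close enough to $g$ on $N$, has exactly one zero in $N$, and this zero lies in $U_P$.

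Choose one embedding for each infinite place of $L_0$, including $\sigma|L_0$. Apply weak approximation to the coefficients in a finite-dimensional subspace of $A$ whose complex span contains $1$ and $g$. This gives $h\in A\otimes L_0$ such that $\sigma h$ is close to $g$ on $N$, and $\tau h$ is close to $1$ on $N$ for the other chosen embeddings $\tau$. The zero of $\sigma h$ in $U_P$ is algebraic, so it equals $\sigma p$ for some $p\in C(F)$. Put $L:=L_0(p)$, and let $z,y_1,\dots,y_m$ now denote the values of these functions at $p$. Then (1) and (2) hold.

Let $\tau$ be as in (3). Replacing $\tau$ by its conjugate if necessary, assume that $\tau|L_0$ is one of the chosen embeddings. The point $\tau p$ is a zero of $\tau h$. If $\tau|L_0\neq\sigma|L_0$, then $\tau h$ has no zero in $N$. If $\tau|L_0=\sigma|L_0$, then $\tau p\neq\sigma p$, and $\sigma p$ is the only zero of $\tau h$ in $N$. In both cases $\tau p\in U_Q$, which gives (3).
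\end{proof}

\begin{prop}\label{oneplace}
Let $\Cal L$ be a line family. Every number field is contained in a totally complex number field $L$ whose places, apart from the one induced by $\sigma$, are all inactive for $\Cal L$.
\end{prop}

\begin{proof}
Enlarge the given field to a field $L_0$ as in the remark in Section \ref{finite}. This takes care of the finite places of all its finite extensions. The sets
\begin{equation}\label{ipfamily}
\{x\in K:\exists y\,(y^2-y=xx'\wedge y\notin S_0\wedge y\in S)\},\qquad x'\in K,\ S_0\in\Cal L_0,\ S\in\Cal L,
\end{equation}
form a definable family. Let $r$ exceed its VC-dimension, and put $m:=r2^r$. Enumerate the subsets $J$ of $\{1,\dots,r\}$ by distinct positive integers $\nu(J)$. Apply Lemma \ref{curve} with the pairs $(i,J)$, $1\leq i\leq r$, as indices, and with
$$c_{iJ}:=2^i3^{\nu(J)},\qquad e_{iJ}=1\iff i\in J,\qquad\eta:=\min\{\eta(\Cal L_0,m),\eta(\Cal L,m)\}.$$
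We obtain $L$, $z$ and elements $y_{iJ}$.

The roots of $y^2-y=c_{iJ}z$ are $y_{iJ}$ and $1-y_{iJ}$. Since $\Cal L_0$ sees $\sigma|L$, some $S_0\in\Cal L_0$ contains all the $1-y_{iJ}$ and none of the $y_{iJ}$. Suppose that another infinite place of $L$ is not inactive for $\Cal L$. By Lemma \ref{seeing}, some $S\in\Cal L$ contains $y_{iJ}$ exactly when $i\in J$. For $x'=3^{\nu(J)}z$, the set \eqref{ipfamily} then contains $2^i$ exactly when $i\in J$. So the family shatters $\{2,4,\dots,2^r\}$, contrary to the choice of $r$.
\end{proof}

\section{Porosity}\label{porosity}

So far we have information only up to sets of density zero. A second use of Fact \ref{EH} turns it into a statement about every algebraic point.

\begin{thm}\label{porous}
Every definable family $\Cal X$ of subsets of $K^n$ is $\sigma$-porous.
\end{thm}

\begin{proof}
We may assume that $\Cal X$ is closed under the maps $x\mapsto\alpha x+\beta$ with $\alpha\in K^\times$ and $\beta\in K^n$. Since $\sigma(F)$ is dense in $\C$, it suffices to find an $X$-homogeneous ball inside $3B$ whose radius does not depend on $X\in\Cal X$.

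Apply Fact \ref{EH} to the relations $x+y\in X$ with $X\in\Cal X$, obtaining $\delta$, $\Cal X_1$ and $\Cal X_2$. Let $\Cal L$ be the line family of $\Cal X_1\cup\Cal X_2$. Let $\eta\in(0,1)$ satisfy Lemma \ref{continuity} for $\eps:=4^{-n}\delta^2\lambda(B)$. Fix $X\in\Cal X$.

\medskip\noindent
\textbf{Claim.} Let $L$ be as in Proposition \ref{oneplace}. There is $z_0\in2B$ such that the set $\{x\in L^n:|\sigma x-z_0|<\eta\}$ is contained in $X$ or disjoint from $X$.

\smallskip\noindent
\emph{Proof of the claim.} For each $k$ take $X_k\in\Cal X_1$ and $X_k'\in\Cal X_2$ as in Fact \ref{EH}, with $A_1=A_2=\Lambda_k(1)/k!$. Passing to a subsequence, assume that the sumsets $X_k+X_k'$ are all contained in $X$ or all disjoint from $X$. By Proposition \ref{limit} and Corollary \ref{reduction}, we may also assume that the corresponding subsets of $\Lambda$ satisfy
$$D_k\to\pi^{-1}(Y)\quad\text{and}\quad D_k'\to\pi^{-1}(Y').$$
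Here $\pi$ is the projection at $\sigma$, and $Y,Y'\subseteq\C^n$ are $\Cal L$-sets of density at least $\delta$ in $B$. Put
$$\Phi(z):=\lambda\big(B\cap Y\cap(z-Y')\big).$$
The integral of $\Phi$ over $2B$ is at least $\delta^2\lambda(B)^2$. So $\Phi(z_0)\geq\eps$ for some $z_0\in2B$. By Lemma \ref{continuity}, applied to $z_0-Y'$, we have $\Phi(z)>0$ whenever $|z-z_0|<\eta$.

Let $x\in L^n$ with $|\sigma x-z_0|<\eta$. For large $k$ we have $k!\,x\in\Lambda$, and $\iota_k(k!\,x)$ tends to $(x,0)$. Hence
$$D_k\cap(k!\,x-D_k')\to\pi^{-1}\big(Y\cap(\sigma x-Y')\big).$$
The limit has positive measure, so the sets on the left are eventually nonempty. This means that $x\in X_k+X_k'$ for large $k$, and the claim follows.

\medskip\noindent
Write $F$ as the union of a chain $L_1\subseteq L_2\subseteq\cdots$ of fields as in Proposition \ref{oneplace}. Let $z_j$ be the centre given by the claim for $L_j$, and let $z$ be an accumulation point of $(z_j)$. Any two points of $F^n$ whose images are within $\eta/2$ of $z$ lie in the set of the claim for some common $j$. So the ball of radius $\eta/2$ around $z$ is $X$-homogeneous.
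\end{proof}

\begin{cor}\label{twodiscs}
There are a definable set $X_0\subseteq K$ and discs $\Delta_1,\Delta_2\subseteq\C$ such that $X_0$ contains $\sigma^{-1}(\Delta_1)$ and is disjoint from $\sigma^{-1}(\Delta_2)$.
\end{cor}

\begin{proof}
Let $\delta$, $\Cal X_1$ and $\Cal X_2$ be given by Fact \ref{EH} for equality on $K$. By Theorem \ref{porous} there is $N\geq2$ with the following property: for $X\in\Cal X_1\cup\Cal X_2$, if a square is divided into $N^2$ equal squares, then one of these is $X$-homogeneous. Divide the unit square into $N^{2j}$ equal squares. By induction on $j$, the proportion of these that are not $X$-homogeneous is at most $(1-N^{-2})^j$. Take $j$ so large that this is less than $\delta$ and $\delta N^{2j}>1$.

Apply Fact \ref{EH} with both $A_1$ and $A_2$ equal to the $\sigma$-preimage of the set of centres of the squares. We get disjoint sets $X_1,X_2$. Each contains the preimage of the centre of a square that is homogeneous for it, and hence the preimage of that whole square. Take $X_0:=X_1$.
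\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Only uniqueness remains. If $\tau:F\to\C$ is neither $\sigma$ nor its conjugate, then $\sigma$ and $\tau$ induce different places on some totally complex number field. By weak approximation, both $\tau(\sigma^{-1}\Delta_1)$ and $\tau(\sigma^{-1}\Delta_2)$ are dense in $\C$. So no disc is $X_0$-homogeneous for $\tau$.
\end{proof}

\section{The real field}\label{realfield}

In this section $\Cal M$ is $\aleph_1$-saturated, and we identify $F$ with $\sigma(F)$. We first recover $\C$ with its topology, and then the real line.

\begin{fact}[\cite{Shelah}]\label{shelah}
The structure $\Msh$ is dependent, and every set definable in it is externally definable in $\Cal M$.
\end{fact}

\noindent
Let $X_1,X_2,\dots$ belong to one definable family of $\Msh$, and let $\Cal U$ be an ultrafilter on the indices. Then the \emph{ultralimit} $\{x:\{j:x\in X_j\}\in\Cal U\}$ is definable in $\Msh$. Indeed, the family is defined by a formula of $\Cal M$ with an external parameter, and we can realize the limit type of the parameters of the $X_j$ over $\Cal M$ and that parameter.

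\begin{lem}\label{monoid}
There are a definable set $W\subseteq K$ and a rational number $c\in(0,1)$ such that:
\begin{enumerate}
\item $1\in W$, $W\cdot W\subseteq W$ and $cW+cW\subseteq W$;
\item $W\cap F$ is bounded, and contains every $u\in F$ with $|u|\leq c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Cal X$ consist of the sets $\alpha X_0+\beta$ with $\alpha\in K^\times$ and $\beta\in K$, where $X_0$ is as in Corollary \ref{twodiscs}. Apply Theorem \ref{porous} three times. We get a rational $c\in(0,1)$ such that, for any three members of $\Cal X$, the unit disc contains a disc of radius $2c$ that is homogeneous for all three. Choose a finite $T\subseteq F\cap B$ such that every point of $B$ is at distance less than $c$ from $T$. Then for any three members of $\Cal X$ there is $g\in T$ such that $g+cB$ is homogeneous for all three.

Say that $X$ \emph{separates} $a\in K$ if $T\subseteq X$ and $(T+a)\cap X=\emptyset$. Let $V$ be the definable set of those $a$ that no member of $\Cal X$ separates. If $u\in F$ and $|u|<c$, then $u\in V$, because $g$ and $g+u$ lie in the same homogeneous disc. Next let $z_1,z_2\in F$ be points of $\Delta_1,\Delta_2$. If $u\in F$ is large, then $x\mapsto z_1+(z_2-z_1)x/u$ maps $T$ into $\Delta_1$ and $T+u$ into $\Delta_2$. The preimage of $X_0$ under this map separates $u$. So $V\cap F$ is bounded.

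We claim that
\begin{equation}\label{convex}
uV+u'V\subseteq V\qquad\text{for all }u,u'\in F\text{ with }|u|,|u'|\leq c.
\end{equation}
Let $a,b\in V$, and suppose that $X\in\Cal X$ separates $ua+u'b$. Take $g\in T$ such that $g+cB$ is homogeneous for $X$, $X-ua$ and $X-ua-u'b$. The set $\Delta:=F\cap(g+cB)$ is contained in the first of these sets and disjoint from the third, since this is true of $g$. It contains $g+uT$ and $g+u'T$. If $\Delta$ is disjoint from $X-ua$, then $u\neq0$ and $u^{-1}(X-g)$ separates $a$. If $\Delta$ is contained in $X-ua$, then $u'\neq0$ and $u'^{-1}(X-ua-g)$ separates $b$. Both are impossible, so \eqref{convex} holds.

Put $W:=\{a\in K:aV\subseteq V\}$. The set $W\cap F$ is bounded, because $V\cap F$ is bounded and has a nonzero element. The other assertions follow from \eqref{convex}.
\end{proof}

\noindent
Put $R:=\bigcup_jc^{-j}W$. By the lemma this is a subring of $K$ containing $F$. It is the union of an increasing chain of uniformly definable sets, so it is definable in $\Msh$. To find a map from $R$ to $\C$ we use \.Zelazko's extension of Gelfand theory. A topological algebra is \emph{locally bounded} if $0$ has a bounded neighbourhood.

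\begin{fact}[\cite{Zelazko}]\label{gelfand}
Every nonzero, commutative, unital, complete, locally bounded complex algebra has a continuous unital $\C$-algebra homomorphism to $\C$.
\end{fact}

\begin{prop}\label{character}
There is a surjective homomorphism $\chi:R\to\C$ that is the identity on $F$, such that $\chi(W)$ is a bounded neighbourhood of $0$ and $\ker\chi$ is definable in $\Msh$.
\end{prop}

\begin{proof}
For $a\in R$ put $\|a\|:=\inf\{|u|:u\in F^\times,\ a\in uW\}$. By Lemma \ref{monoid}, for $a,b\in R$ and $u\in F$ we have
$$\|ua\|=|u|\,\|a\|,\quad\|ab\|\leq\|a\|\,\|b\|,\quad\|a+b\|\leq c^{-2}\max\{\|a\|,\|b\|\},\quad\|1\|>0.$$
For the third of these, note that if $a\in uW$, $b\in u'W$ and $|u'|\leq|u|$, then $ca,cb\in uW$, and so $c^2(a+b)\in uW$. The Hausdorff completion of $R$ for this quasi-seminorm is a ring containing the completion $\C$ of $F$, and it satisfies the hypotheses of Fact \ref{gelfand}. We obtain a continuous homomorphism $\chi:R\to\C$ that is the identity on $F$. It is bounded on $W$, since $\|a\|\leq1$ there.

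Let $z\in\C$ with $|z|<c$. Choose $u_j\in F$ with $|u_j|\leq c$ and $|u_j-z|<c^{j+1}/2$. Then $u_l\in W$ and $u_l-u_j\in c^jW$ for $l\geq j$. By saturation there is $a\in W$ with $a-u_j\in c^jW$ for all $j$, and then $\chi(a)=z$. So $\chi(W)$ is a neighbourhood of $0$, and $\chi$ is surjective.

The ring $R$ is dependent, so it has only finitely many maximal ideals. We recall the known argument (see \cite{dEH}). Given distinct maximal ideals $\mathfrak m_1,\dots,\mathfrak m_r$, choose $a_i\in\mathfrak m_i$ outside the other $\mathfrak m_j$. Then $a_i$ divides $\prod_{j\in J}a_j$ exactly when $i\in J$. So $r$ is bounded by the VC-dimension of divisibility.

Finally, $\ker\chi$ is a maximal ideal. Choose $e\in\ker\chi$ that lies in no other maximal ideal. Then $\ker\chi=\{a\in R:aR+eR\neq R\}$, which is definable in $\Msh$.
\end{proof}

\begin{prop}\label{line}
Let $\Cal C$ be a dependent expansion of $(\C,+,\cdot)$ that defines a bounded neighbourhood of $0$. Suppose that ultralimits of uniformly definable sets are definable in $\Cal C$. Then $\Cal C$ defines $\R$.
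\end{prop}

\begin{proof}
The affine images of the given neighbourhood form a definable family of neighbourhood bases, so closures and interiors of definable sets are definable. Let $Q^+$ be the closure of the interior of that neighbourhood, and let $Q^-$ be the closure of $\C\setminus Q^+$. The sets $Q^+$ and $Q^-$ have the same nonempty boundary $P$, and the complement of each is the interior of the other.

\medskip\noindent
\textbf{Claim.} There are discs $\Delta_1,\dots,\Delta_m$, each meeting $P$, such that for every $h\in\C$ one of the sets $(P\cap\Delta_j)+h$ is contained in $Q^+$ or in $Q^-$.

\smallskip\noindent
\emph{Proof of the claim.} Suppose not. We construct $h_1,h_2,\dots$ and, for $s\in\{+,-\}^l$, discs $\Delta_s$ meeting $P$, such that $\Delta_s+h_i$ lies in the interior of $Q^{s(i)}$ for all $i\leq l$. Start with any disc meeting $P$. Given the discs of level $l$, let $h_{l+1}$ witness that they do not satisfy the claim. For each $s$ and each sign, there is $x\in P\cap\Delta_s$ such that $x+h_{l+1}$ is interior to the set with that sign. Take a small disc around $x$ inside $\Delta_s$ as the corresponding disc of level $l+1$. The translates of $Q^+$ now shatter $\{h_1,\dots,h_l\}$ for every $l$. This contradicts dependence and proves the claim.

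\medskip\noindent
For each $\theta\in\C^\times$, the claim gives $\Delta\in\{\Delta_1,\dots,\Delta_m\}$ and $Q\in\{Q^+,Q^-\}$ such that
$$(P\cap\Delta)+t\theta\subseteq Q\quad\text{for arbitrarily small }t>0.$$
There are finitely many pairs $(\Delta,Q)$, so one of them works for two $\R$-independent vectors $\theta_1,\theta_2$.

Suppose that $x\in Q\cap\Delta$, $t>0$ and $y=x+t\theta_i\in\Delta$. Then $y\in Q$. Otherwise the last point of $Q$ on the segment from $x$ to $y$ would belong to $P\cap\Delta$, and the displayed property would give a later point of $Q$ on the segment. So inside any small parallelogram in $\Delta$ with sides parallel to $\theta_1$ and $\theta_2$, the set $Q$ is closed under adding vectors from the cone spanned by $\theta_1$ and $\theta_2$. Near a point of $P\cap\Delta$, it is therefore the epigraph of a Lipschitz function, with $\theta_1+\theta_2$ as the vertical direction.

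This function is differentiable somewhere. Let $p\in P$ be the corresponding point of its graph. A nonprincipal ultralimit of the sets $j(Q-p)$, $j=1,2,\dots$, lies between an open half-plane and its closure. Its boundary is a definable real line through $0$. Multiplying by a complex constant gives $\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
By Proposition \ref{character}, the field $R/\ker\chi\cong\C$ is interpretable in $\Msh$. The structure induced on it satisfies the hypotheses of Proposition \ref{line}, by Fact \ref{shelah} and the observation after it. So $\chi^{-1}(\R)$ is definable in $\Msh$, and $\chi^{-1}(\R)/\ker\chi$ is the real field. By Fact \ref{shelah}, both $R$ and $\chi^{-1}(\R)$ are externally definable.
\end{proof}

\section{Pairs}\label{pairs}

\subsection{Real closed fields}
We identify the algebraic elements of a real closed field with the field $\Ralg$ of real algebraic numbers.

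\begin{cor}\label{rcf}
Let $K$ be a real closed field interpretable in a distal structure, and let $\Cal X$ be a definable family of subsets of $K^n$. There is $\delta>0$ such that, for all $X\in\Cal X$, every ball of radius $r$ in $\R^n$ contains a ball of radius $\delta r$ whose algebraic points all lie in $X$ or all lie outside $X$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to $K(i)$. For the natural embedding of $\Ralg(i)$, the definable set $\{x+iy:x>0\}$ contains one disc and misses another. As in the proof of uniqueness, $\sigma$ must be this embedding or its conjugate. Now use the family of sets $X+iK^n$.
\end{proof}

\noindent
A structure is \emph{noiseless} if every definable set has interior or is nowhere dense.

\begin{cor}
Every distal expansion of the field $\Ralg$ is noiseless. Every distal expansion of the field $\overline\Q$ has an externally definable real closed subfield of index two.
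\end{cor}

\begin{proof}
The first statement is a special case of Corollary \ref{rcf}. For the second, apply Theorem \ref{main}(2) to an $\aleph_1$-saturated elementary extension, and intersect $\chi^{-1}(\R)$ with $\overline\Q$.
\end{proof}

\begin{remark}
The restriction to algebraic points cannot be dropped. Closed ordered differential fields are distal \cite{CP,FK}, and their constant fields are dense and codense.
\end{remark}

\subsection{Groups of algebraic points}
In the next result $\R$ and $\C$ carry their field structures.

\begin{cor}\label{examples}
No structure elementarily equivalent to one of the following is interpretable in a distal structure:
\begin{enumerate}
\item $(\C,\Gamma)$, where $\Gamma\leq\overline\Q^\times$ has finite rank and is not virtually cyclic, for instance the group of all roots of unity;
\item $(\R,E(\Q))$, where $E$ is an elliptic curve over $\Q$ of positive rank;
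\item $(\R,\Gamma)$, where $\Gamma\leq\R^{>0}$ and $\Gamma\cap\Ralg$ is a dense proper subgroup of $\Ralg^{>0}$, for instance $\Gamma=2^{\Q}$.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose otherwise. After saturating the distal structure, we may assume that it interprets an elementary extension of the given pair. A set definable in the pair keeps the same algebraic points in that extension. So it suffices to find a definable set that violates Theorem \ref{main}(1) or Corollary \ref{rcf}.

For (1) take $X:=\Gamma+i\Gamma$, and let $\sigma$ be any embedding of $\overline\Q$. Discrete subgroups of $\C^\times$ are virtually cyclic, so the closure of $\sigma(\Gamma)$ contains a one-parameter group $\{e^{tw}:t\in\R\}$ with $w\neq0$. The maps $(s,t)\mapsto e^{sw}\pm ie^{tw}$ are local diffeomorphisms at the origin. Hence $\sigma(X)$ is dense in some disc. On the other hand, $X$ lies in the maximal solvable extension of a number field. This is a proper subfield of $\overline\Q$, and its complement contains a coset of $\Q(i)$. So $\sigma(\overline\Q\setminus X)$ is dense in $\C$.

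For (2), the group $E(\Q)$ is dense in the identity component of $E(\R)$. So the first coordinates of its affine points form a set of rational numbers that is dense in an interval. For (3) use $\Gamma$ itself, since the complement of $\Gamma\cap\Ralg$ in $\Ralg^{>0}$ contains a dense coset.
\end{proof}

\noindent
The complex field with the roots of unity is $\omega$-stable (see \cite{vdDG}), and $(\R,2^\Q)$ is dependent by \cite{GH}. Cyclic subgroups of $\R^{>0}$ give distal pairs by \cite{HN}, and the theory of $(\R,\Ralg)$ has a distal expansion by \cite{CP}. So for a group $\Gamma$ of positive algebraic numbers, the theory of $(\R,\Gamma)$ has a distal expansion exactly when $\Gamma$ is cyclic or equal to $\Ralg^{>0}$.

\begin{remark}
After adjoining $i$, Theorem \ref{main} applies to every field with a henselian valuation whose residue field is real closed or algebraically closed of characteristic zero. According to the conjectural classification in \cite{ACGZ}, the only other infinite fields with a distal expansion are henselian with finite residue field. For these an archimedean statement is false: $\Q_p$ is distal, and $\mathbb Z_p\cap\Q$ is dense and codense in $\Q$. We have not determined whether the ring $R$ in Theorem \ref{main}(2) can always be chosen to be a valuation ring of $K$.
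\end{remark}

\end{document}
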